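\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\aco}{aco}
\DeclareMathOperator{\dist}{dist}

\title{Sparse Data Represent Themselves:\\ Assumption-Free Dictionary Learning and Limits on Sparse Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Efficient dictionary learning algorithms come with guarantees when the data lie near a manifold, when the dictionary is incoherent, or when the coefficients are bounded. We show that for every fixed sparsity $s$ none of these hypotheses is needed. If a distribution is $s$-sparse in some dictionary of $m$ atoms, then $m^{1+\gamma}$ random samples represent a typical new point exactly, with coefficients whose $\ell_1$ norm is quasi-polylogarithmic in $m$. Here $\gamma>0$ is arbitrary. For a general distribution, a one-pass multiscale procedure comes within $\eps$ of the error of the best $s$-sparse dictionary of size $m$. It uses about $m^{1+\gamma}\eps^{-6}$ samples and atoms, whatever the ambient dimension, and the exponent of its running time does not depend on $s$.

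Both results follow from a localization theorem for arbitrary systems of sparse vectors, which also limits what a dictionary can do. It implies that linear locally decodable codes over $\R$ or $\mathbb C$ have superpolynomial length for every constant number of queries, and that locally correctable codes of length $m$ over these fields have dimension $m^{o(1)}$. It also implies that a real linear data structure answering $n$ incoherent queries with a constant number of probes needs $n^{1-o(1)}$ cells.
\end{abstract}

\tableofcontents

\section{Introduction}

A dictionary is a finite set $\Phi\subset\R^D$ of vectors, called atoms. A point is $s$-sparse in $\Phi$ if it lies in the span of at most $s$ atoms. Dictionary learning asks for a small dictionary in which a given distribution is approximately sparse. The set of $s$-sparse points is a union of about $m^s$ subspaces when $|\Phi|=m$, and the appeal of the model is that only $m$ vectors describe all of them. The difficulty is that the corresponding optimization problem is not convex.

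One response is geometric. Maggioni, Minsker and Strawn (2016) proved that the Geometric Multi-Resolution Analysis (GMRA) of Allard, Chen and Maggioni (2012) learns a dictionary quickly, with prescribed accuracy, size and sparsity, when the data lie in a thin tube around a manifold. Their bounds do not involve $D$. Liao and Maggioni (2019) extended the theory to adaptive partitions. These constructions fit one affine subspace to each cell of a partition, so they do not exploit atoms that are shared by many subspaces.

A second response is generative. If the dictionary is invertible, incoherent or otherwise well conditioned, and the coefficients are suitably random, the atoms themselves can be recovered (Spielman, Wang and Wright, 2012; Arora, Ge and Moitra, 2014; Barak, Kelner and Steurer, 2015; Ma, Shi and Steurer, 2016; Awasthi and Vijayaraghavan, 2018; Novikov and White, 2023; Christie et al., 2026). Bhaskara and Tai (2019) removed incoherence and randomness, and asked only for a dictionary that represents the data about as well as the best one. The size and sparsity of their output exceed the optimum by factors polynomial in $\Lambda/\eps$, where $\Lambda$ bounds the squared size of the optimal coefficients.

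What remains is cancellation. A unit vector may be sparse only through enormous coefficients: normalized finite differences of nearby points on a manifold are a natural example. Such a vector is almost orthogonal to the atoms that produce it. Two data points that share an atom then need not be correlated, and it is not clear that the data reveal anything about the dictionary.

In this paper we prove that, for fixed $s$, cancellation costs only subpolynomial factors. Among any $m^{1+\gamma}$ vectors in $\R^m$ with at most $s$ nonzero entries each, one is a combination of the others with coefficients of quasi-polylogarithmic $\ell_1$ norm. The entries may be arbitrary real numbers. A random sample is therefore a well-conditioned dictionary for its own distribution, and a greedy multiscale procedure competes with the best dictionary for \emph{every} distribution. As with GMRA, no non-convex problem is solved and the sample size does not depend on $D$.

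The same theorem answers two questions on the existence of good dictionaries, which have been studied in other language. Can many incoherent signals all be sparse in a much smaller dictionary? This is the static data structure problem in the linear model. Can many independent signals remain sparse after a constant fraction of the atoms is erased? This is the problem of locally decodable codes. Over the reals, with arbitrary coefficients, we show that the first is impossible and that the second requires a dictionary of superpolynomial size.

Section \ref{sec:construction} describes the algorithm. Section \ref{sec:main} states the results and compares them with earlier work. Sections \ref{sec:prelim} and \ref{sec:proofs} contain the proofs, with three supporting lemmas proved in the Appendix.

\section{Sampled residual dictionaries}\label{sec:construction}

We begin with an informal version of the learning guarantee. The symbol $\lesssim$ hides constants depending on $s$ and $\gamma$, quasi-polylogarithmic factors in $m$, and logarithms of the failure probability.

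\medskip
\noindent\textbf{Statement of results.} \emph{Fix an integer $s\ge1$ and $\gamma\in(0,1]$. Let $\Pi$ be any probability distribution on the unit ball of $\R^D$, and let $m$ and $\eps$ be given. There is an algorithm that reads $\lesssim m^{1+\gamma}\eps^{-6}$ samples from $\Pi$ and outputs
\begin{itemize}
\item a dictionary $\widehat\Phi$;
\item an encoder that assigns to each $x$ a sparse combination $\widehat P(x)$ of atoms of $\widehat\Phi$.
\end{itemize}
With high probability:
\begin{enumerate}
\item[i.] $|\widehat\Phi|\lesssim m^{1+\gamma}\eps^{-6}$;
\item[ii.] each $\widehat P(x)$ uses $\lesssim\eps^{-4}$ atoms;
\item[iii.] $\E\|X-\widehat P(X)\|^2$ exceeds by at most $\eps$ the error of the best $s$-sparse approximation in the best dictionary of $m$ atoms;
\item[iv.] encoding a point takes $\lesssim Dm^{1+\gamma}\eps^{-8}$ arithmetic operations, and training takes $\lesssim Dm^{2+2\gamma}\eps^{-14}$.
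\end{enumerate}}

\subsection{Notation}

We write $[m]=\{1,\dots,m\}$. For vectors, $\|\cdot\|$ and $\|\cdot\|_1$ are the Euclidean and $\ell_1$ norms. For a matrix, $\|\cdot\|$ is the operator norm, $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm, and $\|\cdot\|_1$ is the largest $\ell_1$ norm of a column. The coordinate vectors are $e_i$, and $\one_T$ is the projection onto the coordinates in $T$. The set $\aco(Y)$ consists of the linear combinations of elements of $Y$ whose coefficients have $\ell_1$ norm at most one. Logarithms are natural unless a base is shown.

A vector in $\R^m$ is $s$-sparse if it has at most $s$ nonzero entries. We write $\Sigma_s(\Phi)$ for the set of points that are $s$-sparse in a dictionary $\Phi$, and
\[
\mathcal E_{s,m}(\Pi)=\inf_{|\Phi|\le m}\ \E\,\dist^2\big(X,\Sigma_s(\Phi)\big),\qquad X\sim\Pi .
\]
The infimum places no restriction on the atoms or on the coefficients.

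\subsection{Definition of the construction}

The construction has $J$ levels with $N$ atoms each. Put $r_0(x)=x$. For $j=1,\dots,J$:
\begin{enumerate}
\item Draw fresh samples $X_{j,1},\dots,X_{j,N}$ from $\Pi$. The atoms of level $j$ are their current residuals, $\psi_{j,i}=r_{j-1}(X_{j,i})$.
\item For any $x$, select the atom of level $j$ that maximizes $|\ip{r_{j-1}(x)}{\psi_{j,i}}|$, breaking ties by index.
\item Let $\widehat P_j(x)$ be the orthogonal projection of $x$ onto the span of the $j$ atoms selected for it so far, and put $r_j(x)=x-\widehat P_j(x)$.
\end{enumerate}
The dictionary has at most $NJ$ atoms, and $\widehat P_J(x)$ is $J$-sparse in it. By Gram--Schmidt orthogonalization, encoding takes $O(DJ(N+J))$ operations. Training consists of $NJ$ encodings. The idea of using residuals of data points as atoms comes from Bhaskara and Tai (2019). Our contribution is the analysis.

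\section{Main results}\label{sec:main}

For $n\ge16$, $s\ge1$ and $\gamma\in(0,1]$, put
\begin{equation}\label{eq:K}
\lambda=\big\lceil 2^{s+3}\gamma^{-1}\log\log n\big\rceil,\qquad K=K(n,s,\gamma)=\exp\big(\lambda^{s^2+2}\big).
\end{equation}
For fixed $s$ and $\gamma$, this is quasi-polylogarithmic in $n$. For fixed $s$, the choice $\gamma=(\log n)^{-c_s}$ with $c_s=1/(s^2+4)$ gives $\log K\le C_s(\log n)^{c_s(s^2+3)}$, and hence
\begin{equation}\label{eq:balance}
Kn^\gamma\le\exp\big(C_s(\log n)^{1-c_s}\big).
\end{equation}
Here and below $C_s$ denotes a constant depending only on $s$.

\subsection{A localized projection for sparse vectors}

Given vectors $y_1,\dots,y_n\in\R^m$, call $T\subseteq[n]$ a \emph{matching} if the $y_i$ with $i\in T$ have pairwise disjoint supports. The following theorem is the source of all our other results.

\begin{theorem}\label{thm:main}
Let $y_1,\dots,y_n\in\R^m$ be nonzero $s$-sparse vectors, with repetitions allowed. Suppose that $n\ge16$ and $n^{1-\gamma}\ge Km$. Then there are a probability vector $w\in\R^n$ and an orthogonal projection $P$ on $\R^n$ such that
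\begin{enumerate}
\item[i.] $\sqrt{w_i}\,y_i=\sum_{l}P_{il}\sqrt{w_l}\,y_l$ for every $i$;
\item[ii.] $\|P\|_1\le K$;
\item[iii.] $\|P\one_T\|\le 1/2$ for every matching $T$.
\end{enumerate}
\end{theorem}

Part i is a family of exact linear relations. Part ii bounds their coefficients, and part iii says that they are not trivial.

\begin{corollary}\label{cor:hull}
Under the hypotheses of Theorem \ref{thm:main}, some $y_i$ lies in $2K\aco\{y_l:l\ne i\}$. Consequently there is $C=C(s,\gamma)$ with the following property. For $m\ge16$ put
\[
N_m=\lceil Cm^{1+\gamma}\rceil,\qquad K_m=\exp\big(C(\log\log m)^{s^2+2}\big).
\]
Then among any $N_m$ $s$-sparse vectors in $\R^m$, one lies in $K_m$ times the absolute convex hull of the others.
\end{corollary}

\begin{remark}
Linear algebra alone bounds the $\ell_1$ norm by about $m$ (Cramer's rule) or $\sqrt m$ (leverage scores). For $s=2$ and vectors of the form $e_a-e_b$, the corollary expresses the fact that a graph with $m^{1+\gamma}$ edges has a short cycle, which underlies graph spanners (Alth\"ofer et al., 1993). For $s\ge3$ there need be no short dependency, since a random family has none. The relations we find involve many vectors with small coefficients.
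\end{remark}

\subsection{Finite sample bounds for dictionary learning}

Fix $s$, $\gamma$ and $m\ge16$. We first treat exactly sparse data.

\begin{theorem}\label{thm:exact}
Let $X,X_1,\dots,X_n$ be i.i.d.\ with values in $\Sigma_s(\Phi)$, where $|\Phi|\le m$. Then
\[
\Pr\big(X\notin K_m\aco\{X_1,\dots,X_n\}\big)\le\frac{N_m}{n+1}.
\]
\end{theorem}

Nothing is assumed about $\Phi$, the supports or the coefficients, and no norm on $\R^D$ is involved. Sampled data points are known to make good dictionaries in practice (Coates and Ng, 2011), and sparse subspace clustering represents points by other points of the same subspace (Elhamifar and Vidal, 2009). In Theorem \ref{thm:exact} the sample may be far too small to contain even one point from the subspace of $X$.

The next theorem allows arbitrary noise and modeling error.

\begin{theorem}\label{thm:learn}
Let $\Pi$ be any probability distribution on the unit ball of $\R^D$, and let $\eps,\alpha\in(0,1)$. Put $\tau=\eps/(4K_m)$ and $M=\lceil4N_m/\eps\rceil$. Run the construction of Section \ref{sec:construction} with
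\[
N=\lceil4M/\tau\rceil,\qquad J=\lceil128\,\tau^{-4}\rceil\,\lceil\log_2(1/\alpha)\rceil .
\]
Then with probability at least $1-\alpha$,
\[
\int\|x-\widehat P_J(x)\|^2\,d\Pi(x)\le\mathcal E_{s,m}(\Pi)+\eps .
\]
\end{theorem}

Since $N\lesssim m^{1+\gamma}\eps^{-2}$ and $J\lesssim\eps^{-4}$, this gives the statement in Section \ref{sec:construction}. The exponent of $m$ cannot be reduced below one. Indeed, for the uniform distribution on $m$ orthonormal vectors, any dictionary with error at most $1/2$ has at least $m/2$ atoms.

\subsection{Limits on sparse representation}

We first consider signals that must stay sparse when atoms are erased. If $x$ is still $s$-sparse after the deletion of any fewer than $\delta m$ atoms, then a greedy choice finds at least $\delta m/s$ disjoint sets of atoms that each span $x$.

\begin{theorem}\label{thm:ldc}
Let $\varphi_1,\dots,\varphi_m$ be vectors in a real vector space, and let $x_1,\dots,x_k$ be linearly independent. Suppose that for each $j\in[k]$ there are $L$ pairwise disjoint sets $S\subseteq[m]$, each of size at most $s$, with $x_j\in\operatorname{span}\{\varphi_\nu:\nu\in S\}$. Then
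\[
kL\le C_s\,m\exp\big(C_s(\log m)^{1-c_s}\big).
\]
The same holds over every field of characteristic zero, with $c_{2s}$ in place of $c_s$.
\end{theorem}

Repeating each $x_j$ exactly $L$ times gives $m=kL$, so the bound is sharp up to a factor $m^{o(1)}$.

With $L\ge\delta m$, the hypothesis is the standard normal form of a linear $s$-query \emph{locally decodable code} with message length $k$ and block length $m$ (Katz and Trevisan, 2000; Dvir and Shpilka, 2007). Thus in characteristic zero, for fixed $s$ and $\delta$ and large $k$,
\[
m\ge\exp\big((\log k)^{1+c}\big)\qquad\text{for some }c=c(s)>0 .
\]
A \emph{locally correctable code} is a list of $m$ vectors, each spanned by $\delta m$ disjoint $s$-tuples of the others. Taking the $x_j$ to be a basis from the list shows that its dimension is at most $m^{o(1)}/\delta$. This is a Sylvester--Gallai theorem for dependencies of any fixed order.

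We next consider incoherent signals.

\begin{theorem}\label{thm:ds}
Let $x_1,\dots,x_n\in\Sigma_s(\Phi)$ be unit vectors, with $n\ge16$ and $|\ip{x_i}{x_l}|<1/(2K)$ for $i\ne l$. Then $|\Phi|>n^{1-\gamma}/K$. In particular, if $s$ and $\beta>0$ are fixed and $|\ip{x_i}{x_l}|\le n^{-\beta}$ for $i\neq l$, then for large $n$
\[
|\Phi|\ge n\exp\big(-C_s(\log n)^{1-c_s}\big).
\]
\end{theorem}

Equivalently, consider a data structure that stores the numbers $\ip{\varphi}{z}$, $\varphi\in\Phi$, and answers each query $\ip{x_i}{z}$ by a fixed linear combination of $s$ stored numbers. For an explicit example, let $z$ assign real weights to the points of $\mathbb F_p^2$, and let the queries ask for the total weight on the graph of a polynomial of degree at most a fixed $d$. There are $n=p^{d+1}$ queries, with coherence at most $d/p$. The input has only $p^2$ entries, yet constant query time requires $p^{d+1-o(1)}$ cells.

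\subsection{Connections to previous work and further remarks}

Theorem \ref{thm:learn} replaces the polynomial dependence on $\Lambda$ in Bhaskara and Tai (2019) by factors that do not involve the coefficients at all. Without a bound on $\Lambda$, the elementary alternatives are to use all $m$ principal directions for every point, or to spend separate atoms on each of the $m^s$ subspaces. The statistical bounds of Maurer and Pontil (2010) and Gribonval et al.\ (2015) concern a global minimizer of the empirical risk, under constraints on the coefficients or the dictionary. Kelner, Koehler, Meka and Rohatgi (2023) study $\ell_1$ representations of the sparse combinations of a \emph{known} ill-conditioned dictionary. For an arbitrary dictionary, their representations have size $m^{\Theta(s)}$.

For locally decodable codes with two queries, exponential lower bounds hold over every field (Dvir and Shpilka, 2007). For three or more queries, the lower bounds known to us are polynomial. They are quadratic for three queries over any field (Woodruff, 2012), nearly cubic for binary codes (Alrabiah et al., 2023), and have exponents tending to one as $s$ grows. Matching vector codes (Efremenko, 2012) have subexponential length and can be built over $\mathbb C$, so an exponential lower bound is false in general.

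Real locally correctable codes with two queries have bounded dimension (Barak, Dvir, Wigderson and Yehudayoff, 2011). For three queries, Dvir, Saraf and Wigderson (2014) proved the bound $m^{1/2-c}$. The much stronger three-query bounds of Kothari and Manohar (2024) concern small finite fields. For data structures with $s$ probes, cell sampling gives space bounds of order $D(n/D)^{1/s}$, and Korten, Pitassi and Impagliazzo (2025) improved the exponent to about $2/s$ in the bit-probe model. Dvir, Golovnev and Weinstein (2019) discuss the linear model and its barriers. To our knowledge, Theorems \ref{thm:ldc} and \ref{thm:ds} are the first bounds of this strength for all constant $s$ with unrestricted real coefficients.

Several ideas in the proof have precedents. The conclusion of Theorem \ref{thm:main} resembles the localization of electrical flows (Schild, Rao and Srivastava, 2018). The link between small-set expansion and the number of large eigenvalues is due to Arora, Barak and Steurer (2010), and clustering of real dependencies appears in Dvir, Saraf and Wigderson (2014). Lemma \ref{lem:identity} is modeled on the connected-kernel equations of many-body scattering (Faddeev, 1961; Weinberg, 1964). Reweighting to flatten leverage scores goes back to Forster (2002); see also Cohen et al.\ (2015). We need to flatten many operators with one set of weights, and use a topological argument for this.

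The results have three limitations. First, $K$ grows quickly with $s$: for fixed $\gamma$ it is $n^{o(1)}$ only up to $s$ of order $(\log\log n)^{1/3}$. Second, Theorem \ref{thm:learn} has additive error and costs polynomial in $1/\eps$, so on a smooth manifold GMRA remains better at high precision. Third, the proof uses orthogonality throughout and does not apply to fields of small positive characteristic.

\section{Preliminaries}\label{sec:prelim}

Let $\Omega$ be a finite set, with maps $\pi_1,\dots,\pi_t:\Omega\to[m]$ and $\xi_1,\dots,\xi_t:\Omega\to\R$. In the application, $\pi_a(i)$ is the location of the $a$th nonzero entry of $y_i$, and $\xi_a(i)$ is its value. Let $\Delta$ be the simplex of probability vectors on $\Omega$. For $w\in\Delta$, define
\[
V_a=\Big\{\big(\sqrt{w_i}\,\xi_a(i)\,v_{\pi_a(i)}\big)_{i\in\Omega}:v\in\R^m\Big\},\qquad V_H=\sum_{a\in H}V_a\quad(H\subseteq[t]).
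\]
Let $P_H$ be the orthogonal projection onto $V_H$, with $P_\emptyset=0$. Our main objects are the M\"obius transforms
\begin{equation}\label{eq:mobius}
\Gamma_H=\sum_{G\subseteq H}(-1)^{|H\setminus G|}P_G,\qquad\text{so that}\qquad P_F=\sum_{H\subseteq F}\Gamma_H .
\end{equation}
Each $\Gamma_H$ is symmetric, has range in $V_H$, and satisfies $\|\Gamma_H\|\le2^t$. We write $\Gamma_H(w)$ when the dependence on $w$ matters.

The first lemma expresses $\Gamma_F$ through products of lower-order operators. Only products that involve every element of $F$ occur.

\begin{lemma}\label{lem:identity}
For $G\subsetneq F\subseteq[t]$,
\[
\Gamma_FP_G=-\sum_{\substack{H\subsetneq F\\ H\not\subseteq G}}\ \sum_{\substack{G'\subseteq G\\ H\cup G'=F}}\Gamma_H\Gamma_{G'} .
\]
\end{lemma}

\begin{proof}
For $U\subseteq F$, let $Z_U$ be the sum of $\Gamma_H\Gamma_{G'}$ over all $H\not\subseteq G$ and $G'\subseteq G$ with $H\cup G'=U$. By \eqref{eq:mobius},
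\[
\sum_{U'\subseteq U}Z_{U'}=(P_U-P_{U\cap G})P_{U\cap G}=0 ,
\]
because $V_{U\cap G}\subseteq V_U$. Induction on $|U|$ gives $Z_U=0$ for every $U$. The terms of $Z_F$ with $H=F$ sum to $\Gamma_FP_G$, and the identity follows.
\end{proof}

The projections are discontinuous at the boundary of $\Delta$, but only in coordinates of weight zero. The next two lemmas record this and show how to work with it. Both are proved in the Appendix.

\begin{lemma}\label{lem:continuity}
Let $i\in\Omega$ and let $p\ge1$ be an integer. The map $w\mapsto\Gamma_H(w)^pe_i$ on $\Delta$ is continuous at every $w$ with $w_i>0$, and vanishes when $w_i=0$.
\end{lemma}

\begin{lemma}\label{lem:topology}
For $h\in[t]$ and $i\in\Omega$, let $\sigma_{h,i}:\Delta\to[0,\infty)$ be continuous at every $w$ with $w_i>0$, and zero when $w_i=0$. Let $n_1+\dots+n_t<|\Omega|$. Suppose that for every $h$ and every $w$,
\[
\sigma_{g,i}(w)\le2\ \text{ for all $g<h$ and all $i$}\quad\Longrightarrow\quad\#\{i:\sigma_{h,i}(w)\ge1\}\le n_h .
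\]
Then there is $w\in\Delta$ with $\sigma_{h,i}(w)\le1$ for all $h$ and $i$.
\end{lemma}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Overview of the proofs}

The projection in Theorem \ref{thm:main} will be $P_{[t]}$, for a suitable subfamily and suitable weights. The operator $\Gamma_H$ is block diagonal, with blocks given by the classes of indices that are linked through the positions in $H$. We show that $\Gamma_H$ has few large eigenvalues per block, and that the corresponding eigenvectors are spread over the block.

The argument is an induction on $|H|$. We first pass to a subfamily in which every pair of partitions expands inside the classes that it generates. Suppose that the lower-order operators are spread. Then each product in Lemma \ref{lem:identity} contracts vectors of small support, and iterating bounds a Schatten norm of $\Gamma_F$. The identity is exact, so small singular values of the original system never appear in a denominator. This is why the amount of cancellation is irrelevant.

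A Schatten bound says that $\Gamma_F$ is spread on average over the coordinates, while the next step of the induction needs this at every coordinate. Lemma \ref{lem:topology} provides weights that close the gap at all levels at once.

\subsection{Proof of Theorem \ref{thm:main}}

Choose $t\le s$ such that at least $n/s$ of the vectors have exactly $t$ nonzero entries, and let $\Omega_0$ be the set of their indices. For $i\in\Omega_0$, let $\pi_1(i)<\dots<\pi_t(i)$ be the support of $y_i$, and let $\xi_a(i)$ be the corresponding entries. Put
\[
\theta=2^{-s}\gamma,\qquad\Lambda_0=4^{t+3}/\theta,\qquad\Lambda_1=(4t)^{1/\theta},
\]
\[
p_h=\lambda^{h-1},\qquad B_1=e^{\lambda^2},\qquad B_h=B_{h-1}^{\,7p_h}\quad(2\le h\le t).
\]
Since $\lambda\ge2^{s+3}$ and $\lambda\theta\ge8\log\log n\ge8$, we have
\begin{equation}\label{eq:constants}
\max\big\{\Lambda_0,\ 5\cdot16^t,\ 2^{s+1}\Lambda_1\big\}\le B_1,\qquad \log B_t\le\lambda^{1+t(t+1)/2}\le\lambda^{s^2+1}.
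\end{equation}

\subsubsection{A regular subfamily}

The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:regular}
There is a nonempty $\Omega\subseteq\Omega_0$ with the following properties. For each nonempty $H\subseteq[t]$ there are a partition of $\Omega$ into \emph{$H$-cells} and an integer $d_H\le n$ such that:
\begin{description}
\item[(R1)] Every $H$-cell has at most $d_H$ elements. If $\pi_a(i)=\pi_a(l)$ for some $a\in H$, then $i$ and $l$ lie in the same $H$-cell.
\item[(R2)] Write $d_a=d_{\{a\}}$. Then $d_a\ge|\Omega_0|^{1-\gamma}/m$. The map $\pi_a$ takes at most $2\Lambda_1|\Omega|/d_a$ values on $\Omega$, and at most $\Lambda_1d_H/d_a$ values on each $H$-cell with $a\in H$.
\item[(R3)] Let $G\cup H=F$ with $G,H$ nonempty, let $T\subseteq\Omega$, and put $\eta=\Lambda_0(|T|/d_F)^{\theta/2}$. Then $T$ is a disjoint union $T'\cup T''$, where $T'$ has at most $\eta d_G$ points in each $G$-cell and $T''$ has at most $\eta d_H$ points in each $H$-cell.
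\end{description}
\end{lemma}

We now use the notation of Section \ref{sec:prelim} on this set $\Omega$. If $a\in H$, then by (R1) the space $V_a$ is spanned by vectors that are each supported in one $H$-cell. Hence $P_G$ for $G\subseteq H$, and therefore $\Gamma_H$, are block diagonal with respect to the $H$-cells.

\subsubsection{Flat weights}

For $h\in[t]$ and $i\in\Omega$, define
\[
\sigma_{h,i}(w)=\max_{|H|=h}\ \frac{d_H}{B_h}\,\big\|\Gamma_H(w)^{p_h}e_i\big\|^2 .
\]
We say that $w$ is \emph{flat up to level $h$} if $\sigma_{g,i}(w)\le2$ for all $g\le h$ and all $i$. Every $w$ is flat up to level $0$.

\begin{lemma}\label{lem:flat}
Let $w$ be flat up to level $h$, and let $|H|=h\ge1$. Then:
\begin{enumerate}
\item[i.] if $T$ has at most $\eta d_H$ points in each $H$-cell, then $\|\Gamma_H\one_T\|\le(2B_h\eta)^{1/(2p_h)}$;
\item[ii.] $\|\Gamma_H\|_1\le B_h$.
\end{enumerate}
\end{lemma}

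\begin{proof}
Write $p=p_h$. The matrix $\one_T\Gamma_H^{2p}\one_T$ is positive semidefinite and block diagonal. Each block has trace at most $\eta d_H\cdot2B_h/d_H$, so the norm of the matrix is at most $2B_h\eta$. For a unit vector $u$ supported on $T$, Jensen's inequality gives $\ip{u}{\Gamma_H^2u}^p\le\ip{u}{\Gamma_H^{2p}u}$. This proves part i.

The vector $\Gamma_H^pe_i$ is supported in one $H$-cell, so the Cauchy--Schwarz inequality gives $\|\Gamma_H^p\|_1\le\sqrt{2B_h}$. For $h=1$ this proves part ii. For $h\ge2$ we use induction. Put $B=B_{h-1}$ and $R=P_H-\Gamma_H=\sum_{G\subsetneq H}\Gamma_G$. Then $\|R\|_1\le2^tB\le B^2-1$. Since $RP_H=P_HR=R$,
\[
\Gamma_H^p=P_H(I-R)^p=(I-R)^p-(I-P_H).
\]
Thus $\Gamma_H=\Gamma_H^p+I-(I-R)^p-R$, and
\[
\|\Gamma_H\|_1\le\sqrt{2B_h}+1+B^{2p}+B^2\le B^{7p}=B_h .\qedhere
\]
\end{proof}

\subsubsection{The spreading estimate}

\begin{proposition}\label{prop:trace}
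Let $|F|=h\ge1$, and let $w$ be flat up to level $h-1$. Then
\[
d_F\,\big\|\Gamma_F^{p_h}\big\|_{\HS}^2\le2^{-t}B_h|\Omega| .
\]
\end{proposition}

\begin{proof}
If $F=\{a\}$, then $\Gamma_F=P_{\{a\}}$ is a projection of rank at most $2\Lambda_1|\Omega|/d_a$, by (R2). The claim follows from \eqref{eq:constants}. Assume now that $h\ge2$, and write $B=B_{h-1}$, $p=p_{h-1}$ and $d=d_F$.

\emph{Step 1: one product.} Let $H$ and $G'$ be proper subsets of $F$ with $H\cup G'=F$. Suppose that $u\in\R^\Omega$, $A>0$ and $x\ge1$ satisfy
\begin{equation}\label{eq:state}
\|u\|_1\le A,\qquad\|u\|\le Ax/\sqrt d .
\end{equation}
We claim that
\begin{equation}\label{eq:onestep}
\|\Gamma_H\Gamma_{G'}u\|_1\le B^2A,\qquad\|\Gamma_H\Gamma_{G'}u\|\le5\cdot2^tB\Lambda_0\,A\,x^{1-\theta/(4p)}/\sqrt d .
\end{equation}
The first bound follows from Lemma \ref{lem:flat}.ii. For the second, put $z=\Gamma_{G'}u$, so that $\|z\|_1\le BA$, and let $T=\{i:|z_i|>BAx/d\}$. Then
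\[
|T|\le d/x,\qquad\|z-\one_Tz\|\le BA\sqrt{x/d}.
\]
Apply (R3) to $T$ and the pair $G',H$. We obtain $T=T'\cup T''$ with $\eta\le\Lambda_0x^{-\theta/2}$. By Lemma \ref{lem:flat}.i, the symmetry of $\Gamma_{G'}$, and $x\ge1$, both $\|\one_{T'}\Gamma_{G'}\|$ and $\|\Gamma_H\one_{T''}\|$ are at most $2B\Lambda_0x^{-\theta/(4p)}$. Now decompose
\[
\Gamma_H\Gamma_{G'}u=\Gamma_H(\one_{T'}\Gamma_{G'})u+(\Gamma_H\one_{T''})\Gamma_{G'}u+\Gamma_H(z-\one_Tz).
\]
The bounds $\|\Gamma_H\|,\|\Gamma_{G'}\|\le2^t$ and $\sqrt x\le x^{1-\theta/(4p)}$ give \eqref{eq:onestep}.

\emph{Step 2: iteration.} Consider tuples $v=(v_G)$ of vectors in $\R^\Omega$, indexed by the nonempty proper subsets $G$ of $F$. Define a linear map on these tuples by
\[
(\mathcal Lv)_H=-\sum_{G:\,H\not\subseteq G}\ \sum_{\substack{G'\subseteq G\\ H\cup G'=F}}\Gamma_H\Gamma_{G'}v_G .
\]
There are at most $8^t$ terms in total. Suppose that $v$, viewed as one long vector, satisfies \eqref{eq:state}. Then so does each $v_G$. By \eqref{eq:onestep} and \eqref{eq:constants}, $\mathcal Lv$ satisfies \eqref{eq:state} with $(A,x)$ replaced by $(B^3A,\,x^{1-\theta/(4p)})$.

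A coordinate vector satisfies \eqref{eq:state} with $A=1$ and $x=\sqrt n$. After $p_h=\lambda p$ applications of $\mathcal L$, we have $A=B^{3p_h}$ and
\[
\log x\le\tfrac12e^{-\lambda\theta/4}\log n\le\frac1{2\log n},
\]
so $x^2\le2$. Summing over the at most $2^t|\Omega|$ coordinate vectors gives
\begin{equation}\label{eq:HS}
d\,\|\mathcal L^{p_h}\|_{\HS}^2\le2^{t+1}B^{6p_h}|\Omega|\le2^{-t}B_h|\Omega| .
\end{equation}

\emph{Step 3: comparison of spectra.} Let $\mathcal V$ be the space of tuples with $v_G\in V_G$ for every $G$. It is invariant under $\mathcal L$, because $\Gamma_H$ has range in $V_H$. The map $Sv=\sum_Gv_G$ sends $\mathcal V$ onto $V_F$, and Lemma \ref{lem:identity} says that
\[
S\mathcal Lv=\Gamma_FSv\qquad(v\in\mathcal V).
\]
Thus the restriction of $\Gamma_F$ to $V_F$ is a quotient of a restriction of $\mathcal L$. Its eigenvalues, with multiplicity, are therefore among those of $\mathcal L$. Moreover $\Gamma_F$ is symmetric and vanishes on $V_F^\perp$. By Schur's inequality, the sum of the squared moduli of the eigenvalues of $\mathcal L^{p_h}$ is at most $\|\mathcal L^{p_h}\|_{\HS}^2$. Hence $\|\Gamma_F^{p_h}\|_{\HS}\le\|\mathcal L^{p_h}\|_{\HS}$, and \eqref{eq:HS} completes the proof.
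\end{proof}

\subsubsection{Assembling the estimates}

If $w$ is flat up to level $h-1$, then Proposition \ref{prop:trace} and Markov's inequality give
\[
\#\{i:\sigma_{h,i}(w)\ge1\}\le n_h:=\binom th2^{-t}|\Omega| .
\]
The numbers $n_1,\dots,n_t$ sum to less than $|\Omega|$. By Lemmas \ref{lem:continuity} and \ref{lem:topology}, there is a $w$ that is flat up to level $t$. Let $P=P_{[t]}$ for this $w$, and extend $w$ and $P$ by zero outside $\Omega$.

For every $v\in\R^m$, the vector $(\sqrt{w_i}\ip{y_i}{v})_{i\in\Omega}$ lies in $V_{[t]}$, so it is fixed by $P$. This is part i. By \eqref{eq:mobius} and Lemma \ref{lem:flat}.ii, $\|P\|_1\le2^tB_t\le K$, which is part ii.

For part iii, let $T$ be a matching. We may assume that $T\subseteq\Omega$. Fix a nonempty $H$ and $a\in H$. The map $\pi_a$ is injective on $T$, so by (R2) the set $T$ has at most $\eta d_H$ points in each $H$-cell, where $\eta=\Lambda_1/d_a$. Also
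\[
d_a\ge\frac{n^{1-\gamma}}{sm}\ge\frac Ks .
\]
Using \eqref{eq:K} and \eqref{eq:constants}, we obtain
\[
2B_{|H|}\eta\le\frac{B_t^2}K\le\exp\big(2\lambda^{s^2+1}-\lambda^{s^2+2}\big)\le4^{-(t+1)p_t}.
\]
Lemma \ref{lem:flat}.i now gives $\|\Gamma_H\one_T\|\le2^{-t-1}$. Summing over $H$ gives $\|P\one_T\|\le1/2$. \qed

\subsection{Proofs of Corollary \ref{cor:hull} and Theorems \ref{thm:exact} and \ref{thm:learn}}

\begin{proof}[Proof of Corollary \ref{cor:hull}]
Choose $i$ with $w_i$ maximal. A single index is a matching, so $P_{ii}=\|Pe_i\|^2\le1/4$. Part i of Theorem \ref{thm:main} gives
\[
(1-P_{ii})\,y_i=\sum_{l\ne i}P_{il}\sqrt{w_l/w_i}\;y_l .
\]
Since $P$ is symmetric, part ii shows that $y_i\in\frac43K\aco\{y_l:l\neq i\}$.

For the second assertion we may assume that all the vectors are nonzero. Choose $n_0=n_0(s,\gamma)\ge16$ such that $K(n,s,\gamma/3)\le n^{\gamma/6}$ for $n\ge n_0$, and put $n=\max\{n_0,\lceil m^{1+\gamma}\rceil\}$. Then
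\[
n^{1-\gamma/3}/K(n,s,\gamma/3)\ge n^{1-\gamma/2}\ge m .
\]
Apply the first assertion, with $\gamma/3$ in place of $\gamma$, to any $n$ of the vectors. For $C$ large, $n\le N_m$ and $2K(n,s,\gamma/3)\le K_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
We use the usual leave-one-out argument. Call one of the $n+1$ points exceptional if it is not in $K_m$ times the absolute convex hull of the other $n$. There are fewer than $N_m$ exceptional points. Otherwise, choose an $s$-sparse coefficient vector for each of $N_m$ of them. Corollary \ref{cor:hull} gives a relation among these coefficient vectors, and the same relation holds among the points, which is a contradiction. By exchangeability, $X$ is exceptional with probability at most $N_m/(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:learn}]
Let $E_j=\int\|r_j\|^2d\Pi$. This is a nonincreasing sequence in $[0,1]$. Condition on the first $j-1$ levels, write $r=r_{j-1}$, and suppose that $E_{j-1}>\mathcal E_{s,m}(\Pi)+\eps$. We show that
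\begin{equation}\label{eq:progress}
\E\,[E_{j-1}-E_j]\ge\tau^4/64 .
\end{equation}

Choose $\Phi$ with $|\Phi|\le m$ whose error is less than $E_{j-1}-\eps$. Let $x^*$ be a measurably chosen nearest point to $x$ in $\Sigma_s(\Phi)$. It is an orthogonal projection of $x$, so $\|x^*\|\le1$. Since $\ip{r(x)}{x}=\|r(x)\|^2$,
\[
\ip{r(x)}{x^*}=\|r(x)\|^2-\ip{r(x)}{x-x^*}\ge\tfrac12\big(\|r(x)\|^2-\|x-x^*\|^2\big).
\]
Hence $\E\ip{r(X)}{X^*}\ge\eps/2$. Apply Theorem \ref{thm:exact} to the law of $X^*$. It shows that there are $b_1,\dots,b_M$ such that $X^*\in K_m\aco\{b_1,\dots,b_M\}$ with probability at least $1-\eps/4$, and $\|b_l\|\le1$ for all $l$. Therefore
\[
\E\max_l|\ip{r(X)}{b_l}|\ge\frac{\eps/2-\eps/4}{K_m}=\tau .
\]

Partition the unit ball into $2M$ sets $A_l$, according to which of the vectors $\pm b_l$ has the largest inner product with $r(x)$. Put $q_l=\Pi(A_l)$ and $\mu_l=\E[r(X)\mid X\in A_l]$. Then $\sum_lq_l\|\mu_l\|\ge\tau$. Call $A_l$ heavy if $q_l\ge1/N$. The other sets contribute at most $2M/N\le\tau/2$ to this sum.

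A heavy set contains one of the $N$ new samples with probability at least $1/2$. The first such sample $X'$ has law $\Pi(\cdot\mid A_l)$. For an independent $X$ with the same law, $\E\ip{r(X)}{r(X')}=\|\mu_l\|^2$. Thus
\[
\E\max_i|\ip{r(X)}{\psi_{j,i}}|\ge\frac12\sum_{l\text{ heavy}}q_l\|\mu_l\|^2\ge\frac12\Big(\sum_{l\text{ heavy}}q_l\|\mu_l\|\Big)^2\ge\frac{\tau^2}8 .
\]
The atoms have norm at most one, so $\|r_j(x)\|^2\le\|r(x)\|^2-\max_i\ip{r(x)}{\psi_{j,i}}^2$. Jensen's inequality gives \eqref{eq:progress}.

Now consider a block of $\lceil128\tau^{-4}\rceil$ consecutive levels, conditionally on the levels before it. The total decrease over the block is at most one. By \eqref{eq:progress} and monotonicity, the error therefore still exceeds $\mathcal E_{s,m}(\Pi)+\eps$ at the end of the block with probability at most $1/2$. There are $\lceil\log_2(1/\alpha)\rceil$ blocks, and the theorem follows.
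\end{proof}

\subsection{Proofs of Theorems \ref{thm:ldc} and \ref{thm:ds}}

\begin{proof}[Proof of Theorem \ref{thm:ldc}]
Put $n=kL$. Since $k,L\le m$, we have $n\le m^2$, and we may assume that $n\ge16$. For each $j$ and each of its $L$ sets, take a coefficient vector that is supported on the set and represents $x_j$. This gives $n$ nonzero $s$-sparse vectors $y_i\in\R^m$. Their indices are partitioned into matchings $T_1,\dots,T_k$, where $\sum_\nu y_{i,\nu}\varphi_\nu=x_j$ for $i\in T_j$.

Suppose that $n^{1-\gamma}\ge Km$, and take $w$ and $P$ from Theorem \ref{thm:main}. Choose $j$ such that $w$ does not vanish on $T_j$. By linear independence, there is a linear functional $\ell$ with $\ell(x_j)=1$ and $\ell(x_{j'})=0$ for $j'\ne j$. Put $v=(\ell(\varphi_\nu))_\nu$. Then $\ip{y_i}{v}$ equals one for $i\in T_j$ and zero otherwise.

The vector $g=(\sqrt{w_i}\ip{y_i}{v})_i$ is thus nonzero and supported on $T_j$. Parts i and iii of Theorem \ref{thm:main} give
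\[
\|g\|=\|Pg\|=\|P\one_{T_j}g\|\le\|g\|/2,
\]
a contradiction. Hence $n<mKn^\gamma$ for every $\gamma\in(0,1]$, and \eqref{eq:balance} proves the real case.

Over $\mathbb C$, regard the space as real and use the $2m$ atoms $\varphi_\nu$ and $\sqrt{-1}\,\varphi_\nu$. The hypothesis then holds with $2s$ in place of $s$. Over any other field of characteristic zero, choose a basis of the span of the atoms. The coordinates of all the vectors in this basis generate a finitely generated field, which embeds in $\mathbb C$. The embedding preserves linear dependence and independence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ds}]
If $|\Phi|\le n^{1-\gamma}/K$, apply Corollary \ref{cor:hull} to the coefficient vectors. It gives an index $i$ with $x_i\in2K\aco\{x_l:l\ne i\}$. Taking the inner product with $x_i$ gives $1<2K\cdot1/(2K)$, a contradiction. For the second assertion, take $\gamma=(\log n)^{-c_s}$ and use \eqref{eq:balance}, which also shows that $n^{-\beta}<1/(2K)$ for large $n$.
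\end{proof}

\appendix
\section*{Appendix: Proofs of the supporting lemmas}
\addcontentsline{toc}{section}{Appendix: Proofs of the supporting lemmas}

\begin{proof}[Proof of Lemma \ref{lem:continuity}]
If $w_i=0$, then every $V_G$ is orthogonal to $e_i$, which gives the second assertion.

Let $w^{(\nu)}\to w$, and let $Z=\{i:w_i>0\}$. Pass to a subsequence along which each $P_G(w^{(\nu)})$ converges, to the orthogonal projection onto a subspace $W_G$. Let $U_G$ be the space $V_G$ formed with all weights equal to one. Then $V_G(w)$ is obtained from $U_G$ by multiplying each coordinate by $\sqrt{w_i}$, and in particular $V_G(w)\subseteq W_G$.

Conversely, let $g\in W_G$ be a limit of vectors $g^{(\nu)}\in V_G(w^{(\nu)})$. The vectors $(g^{(\nu)}_i/\sqrt{w^{(\nu)}_i})_{i\in Z}$ lie in the restriction of $U_G$ to $Z$, which is a closed subspace. Hence $\one_Zg\in V_G(w)$.

It follows that $W_G$ is the direct sum of $V_G(w)$ and a subspace supported outside $Z$. The limiting projection therefore preserves $\R^Z$ and agrees there with $P_G(w)$. Thus $\Gamma_H(w^{(\nu)})^pe_i\to\Gamma_H(w)^pe_i$ for $i\in Z$. Every subsequence has a further subsequence of this kind, so the full sequence converges.
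\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:topology}]
We first note a consequence of compactness. For each $h$ and $\delta>0$, there is $\delta'>0$ with the following property:
\begin{equation}\label{eq:compact}
\begin{gathered}
\text{if $\sigma_{g,i}(w)\le2$ whenever $g<h$ and $w_i\ge\delta'$,}\\
\text{then }\#\{i:w_i\ge\delta/2,\ \sigma_{h,i}(w)\ge1\}\le n_h .
\end{gathered}
\end{equation}
Otherwise take counterexamples with $\delta'\to0$. Pass to a subsequence that converges and has a fixed set of more than $n_h$ offending indices. By the continuity assumption, the limit violates the hypothesis of the lemma.

Fix $\delta_t>0$. Choose $\delta_{t-1},\dots,\delta_1$ in this order, so that whenever $g<h$, the number $\delta_g$ is at most the $\delta'$ associated with $(h,\delta_h)$. Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to zero on $[0,1/2]$ and to one on $[1,\infty)$. The functions
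\[
\tilde\sigma_{h,i}(w)=\chi(w_i/\delta_h)\,\sigma_{h,i}(w)
\]
are continuous on all of $\Delta$. Define
\[
f_i(w)=\sum_{h=1}^t\big(\tilde\sigma_{h,i}(w)-1\big)_+\prod_{g<h}\Big(2-\max_l\tilde\sigma_{g,l}(w)\Big)_+ .
\]
Each $f_i$ is continuous and nonnegative, and vanishes when $w_i=0$. By \eqref{eq:compact}, for a given $w$ the $h$th summand is nonzero for at most $n_h$ indices $i$. Hence at every $w$ at least one $f_i(w)$ is zero.

We claim that $f=(f_i)$ vanishes at some point. This is clear if $|\Omega|=1$. Otherwise, if $f$ has no zero, then $f/\|f\|_1$ is a continuous map from $\Delta$ to its boundary that sends each face into itself. On the boundary it is homotopic to the identity along straight lines. The boundary sphere would then be contractible, which is false.

At a zero of $f$, induction on $h$ gives $\tilde\sigma_{h,i}(w)\le1$ for all $h$ and $i$. Taking $\delta_g\le\delta_t$ for all $g$, as we may, we get $\sigma_{h,i}(w)\le1$ whenever $w_i\ge\delta_t$. Let $\delta_t\to0$ and take a limit point of these vectors. It has the required property.
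\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:regular}]
For a nonempty $\Omega'\subseteq\Omega_0$ and a nonempty $H\subseteq[t]$, join $i,l\in\Omega'$ if $\pi_a(i)=\pi_a(l)$ for some $a\in H$. Call the connected components of this graph the $H$-components of $\Omega'$, and let $d_H(\Omega')$ be their largest size. Choose $\Omega_1$ to maximize
\[
|\Omega'|\prod_Hd_H(\Omega')^{-\theta},
\]
and put $d_H=d_H(\Omega_1)$. Comparison with $\Omega_0$ gives $|\Omega_1|\ge|\Omega_0|^{1-2^t\theta}\ge|\Omega_0|^{1-\gamma}$. Since $\Omega_1$ has at most $m$ components for $H=\{a\}$, we obtain $d_a\ge|\Omega_0|^{1-\gamma}/m$. Components only shrink on passing to a subset, so maximality also gives
\begin{equation}\label{eq:max}
|\Omega'|\le|\Omega_1|\,\big(d_F(\Omega')/d_F\big)^\theta\qquad\text{for all nonempty }\Omega'\subseteq\Omega_1\text{ and }F\subseteq[t].
\end{equation}
From now on, components are those of $\Omega_1$ unless stated otherwise. We delete two kinds of points.

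\emph{Small components.} For each $a$, delete the $\{a\}$-components of size less than $d_a/\Lambda_1$. By \eqref{eq:max}, their union has at most $|\Omega_1|\Lambda_1^{-\theta}=|\Omega_1|/(4t)$ points. In total we delete at most $|\Omega_1|/4$ points.

\emph{Cores.} Fix nonempty $G,H$ with union $F$, and put $\eta(T)=\Lambda_0(|T|/d_F)^{\theta/2}$. Call a nonempty $T\subseteq\Omega_1$ a core if each $G$-component meeting $T$ contains at least $\eta(T)d_G$ points of $T$, and each $H$-component meeting $T$ contains at least $\eta(T)d_H$ points of $T$. A core has $\eta(T)\le1$, so $|T|\le d_F$.

Starting from $\Omega_1$, repeatedly choose a core inside the remaining set, and delete every $G$-component and $H$-component that meets it. Stop when no core remains. A core $T$ causes at most $2|T|/\eta(T)$ deletions, since it meets at most $|T|/(\eta(T)d_G)$ components of the first kind, and similarly for the second.

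No $G$-component or $H$-component meets two chosen cores. So if $\Omega'$ is a union of chosen cores, each $F$-component of $\Omega'$ lies inside a single core. For $j\ge0$, consider the chosen cores with $2^{-j-1}d_F<|T|\le2^{-j}d_F$. By \eqref{eq:max}, they have at most $2^{-j\theta}|\Omega_1|$ points in total. The number of deletions for the pair $G,H$ is therefore at most
\[
\sum_{j\ge0}\frac{2\cdot2^{-j\theta}|\Omega_1|}{\Lambda_02^{-(j+1)\theta/2}}\le\frac{3|\Omega_1|}{\Lambda_0(1-2^{-\theta/2})}\le\frac{12|\Omega_1|}{\theta\Lambda_0}.
\]
Carry out this procedure separately for each of the fewer than $4^t$ pairs. In total it deletes at most $|\Omega_1|/4$ points.

Let $\Omega$ be the set of points never deleted, so that $|\Omega|\ge|\Omega_1|/2$. Define the $H$-cells to be the nonempty intersections of $\Omega$ with the $H$-components. Property (R1) is immediate.

Each value of $\pi_a$ on $\Omega$ corresponds to an $\{a\}$-component with at least $d_a/\Lambda_1$ points. These components are disjoint, and each lies in one $H$-component when $a\in H$. This gives (R2).

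Finally, let $T\subseteq\Omega$. No subset of $T$ is a core for $G,H$, and $\eta$ increases with the size of the set. Hence every nonempty subset of $T$ meets some $G$-cell in between $1$ and $\eta(T)d_G$ points, or some $H$-cell in between $1$ and $\eta(T)d_H$ points. Move these points to $T'$ in the first case and to $T''$ in the second, and repeat with what remains. Each cell is used at most once, because it is emptied when it is used. This proves (R3).
\end{proof}

\section*{References}
\addcontentsline{toc}{section}{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item W.~K. Allard, G. Chen and M. Maggioni (2012). Multi-scale geometric methods for data sets II: Geometric multi-resolution analysis. \emph{Appl. Comput. Harmon. Anal.} 32.
\item O. Alrabiah, V. Guruswami, P.~K. Kothari and P. Manohar (2023). A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation. \emph{STOC}.
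\item I. Alth\"ofer, G. Das, D. Dobkin, D. Joseph and J. Soares (1993). On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.} 9.
\item S. Arora, B. Barak and D. Steurer (2010). Subexponential algorithms for unique games and related problems. \emph{FOCS}.
\item S. Arora, R. Ge and A. Moitra (2014). New algorithms for learning incoherent and overcomplete dictionaries. \emph{COLT}.
\item P. Awasthi and A. Vijayaraghavan (2018). Towards learning sparsely used dictionaries with arbitrary supports. \emph{FOCS}; arXiv:1804.08603.
\item B. Barak, Z. Dvir, A. Wigderson and A. Yehudayoff (2011). Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes. \emph{STOC}.
\item B. Barak, J.~A. Kelner and D. Steurer (2015). Dictionary learning and tensor decomposition via the sum-of-squares method. \emph{STOC}.
\item A. Bhaskara and W.~M. Tai (2019). Approximate guarantees for dictionary learning. \emph{COLT}.
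\item A. Christie, M. Moscoso, A. Novikov, G. Papanicolaou and C. Tsogka (2026). Iterative atom refinement: A monotonicity principle for dictionary learning. arXiv:2609.23812.
\item A. Coates and A.~Y. Ng (2011). The importance of encoding versus training with sparse coding and vector quantization. \emph{ICML}.
\item M.~B. Cohen, Y.~T. Lee, C. Musco, C. Musco, R. Peng and A. Sidford (2015). Uniform sampling for matrix approximation. \emph{ITCS}.
\item Z. Dvir, A. Golovnev and O. Weinstein (2019). Static data structure lower bounds imply rigidity. \emph{STOC}.
\item Z. Dvir, S. Saraf and A. Wigderson (2014). Breaking the quadratic barrier for 3-LCC's over the reals. \emph{STOC}.
\item Z. Dvir and A. Shpilka (2007). Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits. \emph{SIAM J. Comput.} 36.
\item K. Efremenko (2012). 3-query locally decodable codes of subexponential length. \emph{SIAM J. Comput.} 41.
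\item E. Elhamifar and R. Vidal (2009). Sparse subspace clustering. \emph{CVPR}.
\item L.~D. Faddeev (1961). Scattering theory for a three-particle system. \emph{Soviet Physics JETP} 12.
\item J. Forster (2002). A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65.
\item R. Gribonval, R. Jenatton, F. Bach, M. Kleinsteuber and M. Seibert (2015). Sample complexity of dictionary learning and other matrix factorizations. \emph{IEEE Trans. Inform. Theory} 61.
\item J. Katz and L. Trevisan (2000). On the efficiency of local decoding procedures for error-correcting codes. \emph{STOC}.
\item J.~A. Kelner, F. Koehler, R. Meka and D. Rohatgi (2023). Feature adaptation for sparse linear regression. \emph{NeurIPS}.
\item O. Korten, T. Pitassi and R. Impagliazzo (2025). Stronger cell probe lower bounds via local PRGs. \emph{FOCS}.
\item P.~K. Kothari and P. Manohar (2024). An exponential lower bound for linear 3-query locally correctable codes. \emph{STOC}.
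\item W. Liao and M. Maggioni (2019). Adaptive geometric multiscale approximations for intrinsically low-dimensional data. \emph{J. Mach. Learn. Res.} 20.
\item T. Ma, J. Shi and D. Steurer (2016). Polynomial-time tensor decompositions with sum-of-squares. \emph{FOCS}; arXiv:1610.01980.
\item M. Maggioni, S. Minsker and N. Strawn (2016). Multiscale dictionary learning: Non-asymptotic bounds and robustness. \emph{J. Mach. Learn. Res.} 17; arXiv:1401.5833.
\item A. Maurer and M. Pontil (2010). $K$-dimensional coding schemes in Hilbert spaces. \emph{IEEE Trans. Inform. Theory} 56.
\item A. Novikov and S. White (2023). Dictionary learning for the almost-linear sparsity regime. \emph{ALT}; arXiv:2210.10855.
\item A. Schild, S. Rao and N. Srivastava (2018). Localization of electrical flows. \emph{SODA}.
\item D.~A. Spielman, H. Wang and J. Wright (2012). Exact recovery of sparsely-used dictionaries. \emph{COLT}.
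\item S. Weinberg (1964). Systematic solution of multiparticle scattering problems. \emph{Phys. Rev.} 133.
\item D.~P. Woodruff (2012). A quadratic lower bound for three-query linear locally decodable codes over any field. \emph{J. Comput. Sci. Tech.} 27.
\end{list}}

\end{document}
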